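\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}\newcommand{\F}{\mathbf F}\newcommand{\Ad}{\mathbb A}
\newcommand{\cA}{\mathcal A}\newcommand{\cO}{\mathcal O}\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}\newcommand{\cL}{\mathcal L}\newcommand{\cH}{\mathcal H}
\newcommand{\fH}{\mathfrak H}\newcommand{\G}{\Gamma}
\newcommand{\spe}{\operatorname{sp}}\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Lie}{\operatorname{Lie}}

\begin{document}
\title{The Birch and Swinnerton-Dyer conjecture over Shimura curves via supersingular loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Shimura curves, Hecke operators, CM forms, Tate conjecture, Igusa curves}
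\subjclass{11G18, 11G40, 14C25, 11F27}

\begin{abstract}
The $L$-function of the universal abelian surface over a Shimura curve modulo $p$ is a Hecke polynomial of weight $3$. For every indefinite quaternion division algebra over $\Q$ and every level, we prove the full Birch and Swinnerton-Dyer conjecture for this surface at a set of primes $p$ of density one. The ranks are unbounded, and no point of infinite order lifts to characteristic zero. We build the points on the supersingular locus of a unitary Shimura sixfold and extend them by a Lefschetz theorem. The construction also yields the points on Igusa curves predicted by CM forms.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}
\subsection{Introduction}
In this paper we prove the conjecture of Birch and Swinnerton-Dyer (BSD) for the universal abelian surface $\cA$ over a Shimura curve $X_\G$ modulo $p$, for a set of primes $p$ of density one.

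Hoffman, Li, Long and Tu \cite{HLLT} use hypergeometric character sums to compute Frobenius on $H^1(X_\G,V^k(\G)_\ell)$, and hence Hecke eigenvalues in weight $k+2$, for certain modular and Shimura curves. When $k=1$ these eigenvalues have a Diophantine meaning. By Kuga and Shimura \cite{KS} they determine the $L$-function of $\cA$ over the function field of $X_\G$ modulo $p$. BSD then predicts that each Frobenius eigenvalue equal to $p$ times a root of unity is explained by a point of $\cA$. Such eigenvalues are common: every form of weight $3$ with complex multiplication (CM) produces them at half of all primes. The points cannot come from characteristic zero, where the corresponding Hodge structure has no Hodge classes.

Earlier works in this direction concern elliptic curves. Shioda \cite{Shioda} found the extra rank of the universal curve of level $4$, whose total space is a K3 surface. Ulmer \cite{U1,U2} studied the zeros coming from CM forms on Igusa curves, and later constructed local points over modular curves \cite{U3}. The Tate conjecture for abelian varieties over finite fields, obtained recently in \cite{OAI}, does not apply here, since the total space of $\cA$ is not known to have an abelian motive. Tian--Xiao \cite{TX} and Xiao--Zhu \cite{XZ} produce Tate classes from components of supersingular loci. On a curve those components are points, and they contribute nothing to $H^1$.

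Our approach has two main features.
\begin{itemize}
\item[1.] We embed the curve in a ball quotient of dimension $6$. Modulo $p$, the supersingular locus of the sixfold contains a surface which is a complete intersection of ample divisors. Tate's theorem supplies points over this surface, and they extend to the whole sixfold.
\item[2.] The argument needs no $q$-expansions, and no integral model of the curve beyond the generic point of one component. It therefore applies to compact curves and at primes of bad reduction.
\end{itemize}
The ingredients have well-known sources. Theta classes on ball quotients go back to Kazhdan \cite{Ka}, Shimura \cite{Shi} and Borel--Wallach \cite{BW}. The extension argument follows Grothendieck's Lefschetz theory \cite{SGA2}. Our equations for the supersingular locus are generalized Hasse invariants, constructed at unramified primes by Boxer \cite{Bo} and Goldring--Koskivirta \cite{GK}. We give a direct construction that also covers ramified primes.

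\subsection{Main results}
Let $B$ be an indefinite quaternion algebra over $\Q$ of discriminant $D$, with maximal order $O_B$. Put
\[\G(N)=\{\gamma\in O_B^1:\gamma\equiv1\bmod NO_B\}.\]
For $N\ge3$ the curve $X_{\G(N)}$ carries, away from any cusps, a universal abelian surface $\cA$ with multiplication by $O_B$. For each prime $p$ fix an embedding $\bar\Q\to\bar\Q_p$ and write $k=\bar\F_p$. If $p\nmid ND$, the curve and the surface have good reduction.

For an imaginary quadratic field $K$, let $S_3^K(\G)\subset S_3(\G)$ be the subspace coming from forms with CM by $K$ (see \S\ref{ss:complex}). Call $p\nmid ND$ \emph{exceptional} if the Hecke polynomial $T^2-a_pT+\varepsilon(p)p^2$ of some \emph{non-CM} eigenform on $B$ of weight $3$ and principal level $N$ has a root equal to $p$ times a root of unity.

\begin{theorem}\label{thm:main}
Let $D>1$, $N\ge3$, $X=X_{\G(N)}$ and $p\nmid 2ND$.
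\begin{enumerate}
\item We have
\begin{equation}\label{eq:rank}
\rk\cA(k(X))\ \ge\ 4\sum_{K:\ p\text{ inert in }K}\dim S_3^K(\G(N)).
\end{equation}
\item Suppose that $p$ is not exceptional. Then \eqref{eq:rank} is an equality. Moreover, for every model of $(X_k,\cA)$ over a finite field $\F_q$,
\[\rk\cA(\F_q(X))=\operatorname{ord}_{s=1}L(\cA/\F_q(X),s),\]
the Tate--Shafarevich group is finite, and the BSD formula for the leading coefficient holds.
\item The exceptional primes have density zero.
\end{enumerate}
\end{theorem}

For fixed $B$ and $p$, the right side of \eqref{eq:rank} is unbounded in $N$. Indeed, a field $K$ in which $p$ and the divisors of $D$ are inert gives infinitely many twist classes of CM forms on $B$ that are unramified at $p$. The case $D=6$ covers the principal congruence subgroups of the triangle group $(2,4,6)$ studied in \cite{HLLT}.

More can be said when $p$ divides the level. The reduction of the curve attached to $\G(N)\cap\G_1(p)$ consists of two copies of the Igusa curve $\mathrm{Ig}$ of level $p$ over $X_{\G(N)}$. Here the fields $K$ ramified at $p$ contribute.

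\begin{theorem}\label{thm:igusa}
Let $D\ge1$, $N\ge1$, and let $p\ge5$ be a prime not dividing $ND$. Then
\[\rk\cA(k(\mathrm{Ig}))\ \ge\ 2\sum_{K:\ p\text{ ramified in }K}\dim S_3^K(\G(N)\cap\G_1(p)).\]
In particular, for $p\equiv3\bmod4$ and $p>3$, the universal elliptic curve over the classical Igusa curve of level $p$ over $k$ has rank at least the class number of $\Q(\sqrt{-p})$.
\end{theorem}

The last assertion supplies the points predicted by the $L$-function in \cite{U1}.

We now outline the proofs. In \S\ref{S:sheaves} we state a specialization result, Theorem \ref{thm:sp}, which implies both theorems. The Lefschetz theorem is proved in \S\ref{S:lef}, and its hypotheses are checked for unitary Shimura sixfolds in \S\ref{S:unitary}. In \S\ref{S:theta} we extend CM classes from the curve to the sixfold and prove Theorem \ref{thm:sp}. Theorems \ref{thm:main} and \ref{thm:igusa} are deduced in \S\ref{S:proofs}. In \S\ref{S:further} we derive the Tate conjecture for the total space and say what remains open.

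\section{Automorphic sheaves and Tate classes}\label{S:sheaves}
From now on we allow $D=1$. Fix an odd prime $p\nmid D$, a prime $\ell\ne p$, and isomorphisms $\bar\Q_\ell\cong\C\cong\bar\Q_p$, the second compatible with the chosen embedding of $\bar\Q$. The letter $\cO$ denotes the ring of integers of a finite extension of $\Q_p$, which we enlarge freely.

\subsection{Complex automorphic sheaves}\label{ss:complex}
Let $G=B^1$, and let $B^+$ be the group of elements of positive norm. Let $\G\subset G(\Q)$ be a torsion-free congruence subgroup, and put $Y_\G=\G\backslash\fH$. A point $\tau\in\fH$ gives a complex structure on $B\otimes\R$ by left multiplication. The fibre $\cA_\tau$ is the quotient of $B\otimes\R$ by a $\G$-stable lattice. Only its isogeny class will matter. Thus the homology local system of $\cA$ is $B$, with $\G$ acting on the left, and right multiplications are quasi-endomorphisms of $\cA$.

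As a $G$-module, $B\otimes\C$ is the sum of two copies of the standard representation. The Eichler--Shimura isomorphism therefore reads
\begin{equation}\label{eq:ES}
H(\G):=H^1_{\rm par}(\G,B\otimes\C)\cong\bigl(S_3(\G)\oplus\overline{S_3(\G)}\bigr)^{2}.
\end{equation}
Let $S_3=\bigcup_\G S_3(\G)$. For a cuspidal automorphic representation $\pi$ of $B^\times(\Ad)$ of weight $3$, let $S(\pi)\subset S_3$ consist of the restrictions to $\fH\times\{1\}$ of the holomorphic forms in $\pi$. The characteristic functions of the components of an adelic Shimura curve are linear combinations of finite-order characters of the reduced norm. Hence $S_3$ is the direct sum of the spaces $S(\pi)$, with $\pi$ taken up to twist. Let $H(\pi,\G)$ be the summand of \eqref{eq:ES} given by $S(\pi)\cap S_3(\G)$.

We say that $\pi$ has CM by $K$ if its Jacquet--Langlands transfer is induced from a Hecke character $\psi$ of $K$. The space $S_3^K(\G)$ is the sum of the spaces $S(\pi)\cap S_3(\G)$ for these $\pi$.

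\begin{lemma}\label{lem:irr}
The space $S(\pi)$ is irreducible under $B^+$.
\end{lemma}
\begin{proof}
Let $\Pi$ be the space of holomorphic forms in the sum of the finite-order twists of $\pi$, and let $0\ne f\in S(\pi)$. Let $\Pi'\subset\Pi$ consist of the forms whose restriction to $\fH\times\{g\}$ lies in the span of $B^+f$ for every $g\in B^\times(\Ad_f)$. It contains the extension of $f$ by zero from the identity component at a small level. It is stable under $B^\times(\Ad_f)$ and under twisting. Multiplicity one gives $\Pi'=\Pi$, so $B^+f$ spans $S(\pi)$.
\end{proof}

\subsection{$\ell$-adic automorphic sheaves}
For an abelian scheme $A$ over a variety $T$ over an algebraically closed field, put
\[H(T,A)=H^1(T,V_\ell A\otimes\bar\Q_\ell).\]
Let $P(T,A)$ be the subspace spanned by the Kummer classes of the sections of $A$.

If $T$ is defined over $k$, choose a model over a finite field. Let $H(T,A)^{\rm t}$ be the sum of the generalized eigenspaces of Frobenius whose eigenvalues are roots of unity. This subspace contains $P(T,A)$. The projection $x\mapsto x^{\rm t}$ onto it, along the other generalized eigenspaces, does not depend on the model. It commutes with pullback and with homomorphisms of abelian schemes.

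By Deligne \cite{De} and Ohta \cite{Oh}, $H(\pi,\G)\subset H(Y_\G,\cA)$ is stable under an open subgroup of $\operatorname{Gal}(\bar\Q/\Q)$, and its constituents occur in $\rho_\pi(1)$. Here $\rho_\pi$ is the two-dimensional representation whose Frobenius polynomials are the Hecke polynomials of $\pi$.

Suppose that $\pi$ has CM by $K$. Then $\rho_\pi(1)$ is induced from a Hecke character of infinity type $\alpha\mapsto(\alpha/\bar\alpha)^{\pm1}$. Evaluating the character at $p$, or at a generator of a power of a prime above $p$, gives the following.
\begin{itemize}
\item[(a)] If $p$ does not split in $K$, the decomposition group at $p$ acts on $\rho_\pi(1)$ through a finite quotient.
\item[(b)] If $p$ splits in $K$, no Frobenius eigenvalue on $\rho_\pi(1)$ at $p$ is a root of unity.
\end{itemize}

\subsection{Specialization}
Let $\mathcal T$ be smooth over $\cO$, not necessarily proper, and let $A$ be an abelian scheme over $\mathcal T$. By local acyclicity, the nearby cycles of $V_\ell A$ are $V_\ell A$ itself. We obtain a map
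\[\spe:H(\mathcal T_{\bar\Q_p},A)\longrightarrow H(\mathcal T_k,A),\]
which is Galois equivariant and functorial in $\mathcal T$ and $A$.

\begin{defn}
A \emph{test curve} for $\G$ consists of a smooth curve $\cC$ over $\cO$ with $\cC_k$ irreducible, a map $\cC_{\bar\Q_p}\to Y_\G$, and an extension of the pullback of $\cA$ to an abelian scheme over $\cC$ which is not isotrivial on $\cC_k$. A class $x\in H(Y_\G,\cA)$ is \emph{$p$-algebraic} if $\spe(x)^{\rm t}\in P(\cC_k,\cA)$ for every test curve.
\end{defn}

\begin{lemma}\label{lem:level}
Let $\G'\subset\G$ be a congruence subgroup. A class is $p$-algebraic if and only if its restriction to $\G'$ is. The $p$-algebraic classes are preserved by translation by $B^+$ and by right multiplication by $B$.
\end{lemma}
\begin{proof}
Let $C'\to C$ be a dominant map of smooth connected curves over $k$. We claim that a class on $C$ lies in $P(C,A)$ whenever its pullback lies in $P(C',A)$. For an open immersion this holds because restriction is injective on $H^1$ and sections extend. For a finite \'etale map it follows by taking traces. For a finite radicial map, cohomology is unchanged and a $p$-power multiple of each section descends. The claim follows from these three cases. In particular, we may always shrink a test curve.

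Now take a test curve $\cC$ for $\G$, and normalize it in the pullback of $Y_{\G'}\to Y_\G$. After enlarging $\cO$, the special fibre of the normalization is generically reduced \cite{Epp}. The normalization therefore contains a test curve for $\G'$ whose special fibre dominates $\cC_k$. With the claim, this proves the ``if'' part. The converse is clear.

An element $\gamma\in B^+$ gives an isomorphism $Y_\G\to Y_{\gamma\G\gamma^{-1}}$ covered by a quasi-isogeny of the abelian surfaces. Good reduction at the generic point of $\cC_k$ is an isogeny invariant, and homomorphisms of abelian schemes extend over a normal base \cite[I.2.7]{FC}. This proves the last assertion.
\end{proof}

\begin{theorem}\label{thm:sp}
Suppose that $\pi$ has weight $3$ and CM by $K$, that $p$ does not split in $K$, and that $\pi_p$ is not supercuspidal. Then every class in $H(\pi,\G)$ is $p$-algebraic, for every $\G$.
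\end{theorem}

By (a), the specialization of such a class is its own projection to $H(\cC_k,\cA)^{\rm t}$. So the theorem says that it is a linear combination of Kummer classes.

\section{A Lefschetz theorem for sections}\label{S:lef}
All varieties in this section are over $k$.

\subsection{Supersingular families}
\begin{lemma}\label{lem:ss}
Let $Z$ be a reduced projective scheme, and let $A/Z$ be an abelian scheme of dimension $g$ with supersingular fibres. Then $H(Z,A)^{\rm t}=P(Z,A)$.
\end{lemma}
\begin{proof}
Let $E/k$ be a supersingular elliptic curve. Every geometric generic fibre of $A$ is isogenous to $E^g$ \cite[Theorem 4.2]{Oort}. By \cite{dJ}, there is a surjection $Z_0\to Z$ with $Z_0$ smooth and projective, over which $A$ is isogenous to the constant scheme $E^g$. Choose also a surjection $Z_1\to Z_0\times_ZZ_0$ with $Z_1$ smooth and projective.

Let $T$ be a component of $Z_0$ or $Z_1$. Since $E(k)$ is torsion,
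\[A(T)\otimes\Q=\operatorname{Hom}(\operatorname{Alb}T,E^g)\otimes\Q,\qquad
H(T,A)=\operatorname{Hom}(V_\ell\operatorname{Alb}T,V_\ell E^g)\otimes\bar\Q_\ell .\]
Frobenius is semisimple on the second space. Tate's theorem \cite{Tate} shows that the Kummer map $A(T)\otimes\bar\Q_\ell\to H(T,A)^{\rm t}$ is bijective.

Let $x\in H(Z,A)^{\rm t}$. Its restriction to $Z_0$ lies in the kernel of the difference map
\[A(Z_0)\otimes\bar\Q_\ell\to A(Z_1)\otimes\bar\Q_\ell .\]
So it is a linear combination of sections $s\in A(Z_0)$ whose two pullbacks to $Z_1$ agree.

For such an $s$, the image of $s:Z_0\to A$ maps to $Z$ by a finite universal homeomorphism. Some power $F_Z^a$ of the absolute Frobenius factors through this image, which gives a section of $A^{(p^a)}$ over $Z$. Applying the iterated Verschiebung gives a section of $A$ over $Z$ whose pullback is $p^as$.

After subtracting an element of $P(Z,A)$, we may thus assume that $x$ vanishes on $Z_0$. By cohomological descent, the kernel of $H(Z,A)\to H(Z_0,A)$ is a subquotient of $H^0(Z_0\times_ZZ_0,V_\ell A)\otimes\bar\Q_\ell$. This space has weight $-1$, so none of its Frobenius eigenvalues is a root of unity. Hence $x=0$.
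\end{proof}

\subsection{Extension of sections}
We use a theorem of Hironaka and Matsumura \cite[Theorems 2.7 and 3.3]{HM}. Let $f:T\to\mathbf P^n$ be a finite surjection from an integral variety, and let $Z$ be the preimage of a linear subspace of positive dimension. Then the ring of formal rational functions on the completion of $T$ along $Z$ equals $k(T)$. In particular, $Z$ is connected.

\begin{prop}\label{prop:lef}
Let $\bar W$ be an integral normal projective variety of dimension $6$, with an ample line bundle $L$. Let $W\subset\bar W$ be a smooth open subset with finite complement, and let $A/W$ be a polarized abelian scheme. Suppose that there are reduced closed subschemes
\[W=W_0\supset W_1\supset W_2\supset W_3\]
such that each $W_j$ is the zero set of a section $h_j$ of a positive power of $L$ on $W_{j-1}$, and $A$ is supersingular on $W_3$. Then $H(W,A)^{\rm t}=P(W,A)$.
\end{prop}
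\begin{proof}
\emph{Step 1: a complete intersection in $W_3$.} We choose sections $s_0,\dots,s_3$ of powers of $L$ on $\bar W$ such that the common zero set $Z_j$ of $s_0,\dots,s_j$ lies in $W_j$ and has pure dimension $5-j$. Take for $s_0$ a nonzero section that vanishes at no point of $\bar W\setminus W$.

Suppose $Z_{j-1}$ is given. Let $Z'$ be the union of its components on which $h_j$ vanishes identically, and let $Z''$ be the union of the others. Choose a section $u$ of a large power of $L$ that vanishes on $Z''$ but on no component of $Z'$. Replace $h_j$ and $u$ by powers of the same large degree. On $Z_{j-1}$, the section $h_j+u$ vanishes on no component, and all its zeros lie in $W_j$. Let $s_j$ be a lift of it to $\bar W$.

After taking powers, we may assume that all the $s_j$ are sections of $L$, and that three further sections complete them to a finite map $\bar W\to\mathbf P^6$. The scheme
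\[Z=\{s_0=s_1=s_2=s_3=0\}\subset W\]
is the preimage of a plane. It is a projective Cohen--Macaulay surface on which $A$ is supersingular. Its ideal $I$ has the property that $I^m/I^{m+1}$ is a sum of copies of $L^{-m}|_Z$.

\emph{Step 2: formal extension.} The obstruction to lifting a section of $A$ through a square-zero ideal $J$ is additive in the section and lies in $H^1(\Lie A\otimes J)$. This group is killed by $p$. Since $Z$ is a Cohen--Macaulay surface, Serre duality and Serre vanishing give an integer $m_0\ge1$ such that
\[H^1(Z,\Lie A\otimes L^{-m})=0\qquad(m\ge m_0).\]
Let $s\in A(Z_{\rm red})$. Some multiple $p^as$ lifts to the scheme defined by $I^{m_0}$, and all later obstructions vanish. So $p^as$ extends to a section $\hat s$ over the completion $\hat W$ of $W$ along $Z$.

\emph{Step 3: algebraization.} Embed $A$ in $\mathbf P^r\times W$. The formal scheme $\hat W$ is regular and connected, so a nonzero homogeneous coordinate of $\hat s$ is nowhere a zero divisor. The ratios of the coordinates are therefore formal rational functions, and by Hironaka--Matsumura they lie in $k(W)$. They define a rational section of $A$. By Weil's extension theorem it is defined on all of the smooth variety $W$, and its completion is $\hat s$. Thus $P(W,A)\to P(Z_{\rm red},A)$ is surjective.

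\emph{Step 4: injectivity on cohomology.} Let $W'\to W$ be a connected finite \'etale cover. Apply Hironaka--Matsumura to the normalization of $\bar W$ in $W'$. It shows that the preimage of $Z$ in $W'$ is connected. Hence $\pi_1(Z)\to\pi_1(W)$ is surjective, and $H(W,A)\to H(Z_{\rm red},A)$ is injective.

Finally, let $x\in H(W,A)^{\rm t}$. By Lemma \ref{lem:ss} and Step 3, $x$ agrees on $Z_{\rm red}$ with an element of $P(W,A)$. By Step 4 the two classes are equal.
\end{proof}

\section{Unitary Shimura sixfolds}\label{S:unitary}
\subsection{The groups to be considered}\label{ss:groups}
Let $K\subset B$ be an imaginary quadratic field in which $p$ does not split. Let $\delta\in K$ be a square root of its discriminant. Regard $B$ as a $K$-plane by right multiplication, and put $V=B\oplus K^5$. We give $V$ the alternating form
\[\langle(x,x'),(y,y')\rangle=\pm\operatorname{trd}(x\delta\bar y)+\operatorname{Tr}_{K/\Q}\Bigl(\delta^{-1}\sum_i x_i'\bar y_i'\Bigr).\]
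The sign is chosen so that the first term polarizes the complex structures given by $\tau\in\fH$.

This form is the trace of a skew-hermitian form, which has signature $(1,1)$ on $B$ and is definite on $K^5$. Let $G'=\mathrm{SU}(V)$. Then $G=\mathrm{SU}(B)\subset G'$ and $G'(\R)\cong\mathrm{SU}(6,1)$. We obtain an embedding of $\fH$ in the complex $6$-ball $\mathbb B$.

Since $p\nmid D$, the plane $B\otimes\Q_p$ is the sum of two isotropic $K_p$-lines. Choose an $O_{K,p}$-lattice in one line and its dual lattice in the other. Adding $O_{K,p}^5$ gives a self-dual $O_{K,p}$-lattice $\Lambda_p\subset V\otimes\Q_p$. Choose a self-dual $\Z$-lattice $\Lambda\subset V$ with this completion. It is stable under an order $R\subset O_K$ of index prime to $p$.

For $M\ge3$ prime to $p$, let $\Delta(M)\subset G'(\Q)$ be the principal congruence subgroup of level $M$ for $\Lambda$. Let $\Delta\subset\Delta(M)$ be any subgroup of index at most $2$. The sixfold $Y=\Delta\backslash\mathbb B$ carries a principally polarized abelian scheme $A$ of dimension $7$. For $\G\subset\Delta\cap G(\Q)$ there is a morphism $Y_\G\to Y$. The pullback of $A$ is isogenous to $\cA\times E_K^5$, where $E_K$ is an elliptic curve with CM by $K$.

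\subsection{Integral models}
Let $\mathcal S$ be the Siegel moduli scheme over $\cO$ of genus $7$ and level $M$. Let $\mathcal S^*$ be its minimal compactification, to which the determinant of the Hodge bundle $\omega$ extends as an ample line bundle \cite[V.2]{FC}.

Let $\mathcal M$ be the moduli scheme obtained by adding an action of $R$ of signature $(6,1)$, compatible with the Rosati involution. When $p$ ramifies in $K$ we also impose Pappas's wedge condition. Then $\mathcal M$ is finite over $\mathcal S$, and $\Delta(M)\backslash\mathbb B$ is a component of its geometric generic fibre. We use the following facts.
\begin{itemize}
\item If $p$ is inert, $\mathcal M$ is smooth \cite[\S5]{Ko}.
\item If $p$ is ramified, $\mathcal M$ is smooth outside finitely many closed points of its special fibre \cite[Theorem 4.5]{Pa}. On that fibre, the wedge condition says that a uniformizer of $K_p$ acts on $\omega$ with rank at most one.
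\end{itemize}

Let $\bar\cY$ be the normalization of $\mathcal S^*$ in $Y$. Over $\mathcal S$ it is a cover of degree at most $2$ of a component of $\mathcal M$, \'etale on the generic fibre. Adjoin a square root of a uniformizer to $\cO$ before normalizing. Since $p$ is odd, Abhyankar's lemma and purity of the branch locus then show that this cover is \'etale over the smooth locus of $\mathcal M$.

Let $\cY\subset\bar\cY$ be the preimage of that smooth locus, with the finitely many superspecial points removed. It is smooth over $\cO$, and $A$ extends to it.

\begin{lemma}\label{lem:boundary}
The set $\bar\cY_k\setminus\cY_k$ is finite.
\end{lemma}
\begin{proof}
It suffices to bound the images in $\mathcal S^*$ of the points $y\in\bar\cY(k)$ lying over the boundary. By flatness, $y$ is the specialization of a point of $Y(\bar\Q_p)$. The corresponding abelian variety has a Raynaud extension with nonzero toric part. The image of $y$ classifies the reduction of the polarized abelian part, together with a level structure \cite[V.2]{FC}.

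The rational character group of the torus is a $K$-vector space, so its Lie algebra has signature $(r,r)$ with $r\ge1$. Hence $r=1$, and the abelian part has signature $(5,0)$. Principally polarized complex abelian varieties with such an $R$-action correspond to definite hermitian lattices of fixed rank and discriminant. There are finitely many of these, and so finitely many reductions.
\end{proof}

\subsection{Hasse invariants}
\begin{prop}\label{prop:sixfold}
We have $H(\cY_k,A)^{\rm t}=P(\cY_k,A)$.
\end{prop}
\begin{proof}
Let $W$ be a component of $\cY_k$. Let $\bar W$ be the normalization of its closure in $\bar\cY_k$, and put $L=\det\omega$. By Lemma \ref{lem:boundary}, we need only construct the subschemes $W_j$ of Proposition \ref{prop:lef}.

Let $\cH=H^1_{\rm dR}(A/W)$. Then $\cH/\omega=\omega^\vee$, and the Frobenius map $F:\cH^{(p)}\to\cH$ has kernel and cokernel isomorphic to $\omega^{(p)}$. Over a perfect affine scheme mapping to $W$, let $\mathbb D$ be the contravariant Dieudonn\'e module of $A$. It is finite projective over the Witt vectors and reduces to $\cH$ modulo $p$. We define a module $\mathbb N$, a uniformizer $\varpi$, and an operator $\Psi$ which is semilinear for the $q$-power Frobenius.

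\emph{Inert case.} The action of $O_{K,p}$ splits $\mathbb D$, $\cH$ and $\omega$ into two parts. We index them by $0$ and $1$ so that $\omega_1$ has rank one. Put
\[\mathbb N=\mathbb D_0,\qquad\varpi=p,\qquad\Psi=F^2,\qquad q=p^2.\]
Modulo $p$, the map $\Psi$ factors through $(\cH_0/\omega_0)^{(p^2)}=\omega_1^{-p^2}$. If it vanished at a point, then duality would give $F^2\mathbb D=p\mathbb D$ there, and the point would be superspecial. So its image is a line subbundle $\cL\cong\omega_1^{-p^2}$.

Computing $\det\cH_0$ with the Hodge filtration and with the image of $F$ gives
\[(\det\omega_0\otimes\omega_1^{-1})^{p+1}\cong\cO_W.\]
Thus $L\cong\omega_1^2$ up to torsion.

\emph{Ramified case.} Take a uniformizer $\varpi$ of $K_p$ with $\bar\varpi=-\varpi$, and put
\[\mathbb N=\mathbb D,\qquad\Psi=F,\qquad q=p.\]
The sheaf $\cH$ is locally free over $\cO_W[\varpi]/(\varpi^2)$. If $\varpi$ killed $\omega$ at a point, then $F\mathbb D=\varpi\mathbb D$ there, and the point would be superspecial. So $\lambda=\varpi\omega$ is a line bundle. By transposition, $\varpi(\cH/\omega)\cong\lambda^{-1}$. The image of $\Psi$ in $\cH/\varpi\cH$ is therefore a line subbundle $\cL\cong\lambda^{-p}$.

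The surjections $\omega\to\lambda$ and $\varpi\cH\to\lambda^{-1}$ both have kernel $\omega\cap\varpi\cH$. Also $(\det\varpi\cH)^2\cong\det\cH\cong\cO_W$. Thus $L\cong\lambda^2$ up to torsion.

\emph{The equations.} In both cases a positive power of $\cL^{-1}$ is a positive power of $L$. Put $\Psi_j=\varpi^{1-j}\Psi^j$. We construct $W_j$ so that $\Psi_{j+1}$ preserves $\mathbb N$ over the perfection of $W_j$. This holds for $W_0=W$.

Suppose that $\Psi_j$ preserves $\mathbb N$ over the perfection of $W_{j-1}$. Consider $\Psi\Psi_j=\Psi_j\Psi$ modulo $\varpi$. The first expression shows that its image lies in $\cL$. The second shows that its linearization factors through the quotient $\cL^{q^j}$ of its source. It is therefore given by a section of $\cL^{1-q^j}$. A suitable power of this section descends to a section $h_j$ of a positive power of $L$ on $W_{j-1}$. Let $W_j$ be its reduced zero set. Over the perfection of $W_j$ the operator $\Psi\Psi_j$ is divisible by $\varpi$, as required.

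\emph{Supersingularity.} At a point of $W_3$, consider $\Phi=\varpi^{-1}\Psi$ on $\mathbb N[1/p]$, which has rank $7$. Normalize slopes by $v(\varpi)=1$. The slopes of $\Phi$ are the numbers $2a-1$, where $a$ runs through the slopes of $A$, so they are symmetric about $0$. Since $\varpi\Phi^4=\Psi_4$ preserves a lattice, every slope is at least $-1/4$.

At most three slopes are negative, and their sum is an integer by the Dieudonn\'e--Manin theorem. This sum is at least $-3/4$, so it is zero. Hence all slopes of $\Phi$ vanish, and $A$ is supersingular on $W_3$.
\end{proof}

\section{Theta series}\label{S:theta}
We keep the notation of \S\ref{ss:groups}.

\subsection{Classes on the sixfold}
Let $\Omega_V=\Omega_B\otimes\Omega'$ be the adelic Weil representation of $V=B\oplus K^5$, and let $\Theta_V=\Theta_B\otimes\Theta'$ be the theta distribution. We use the standard additive character or its inverse, whichever makes the raising operators below holomorphic. The metaplectic cover splits over $G'(\Ad)$, and $\Theta_V$ is invariant under $G'(\Q)$ \cite{Ku}. The subgroup $G(\Ad)$ acts through the first factor.

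At $p$, let $\varphi_p\otimes\varphi_p'$ be the vector fixed by the lattice $\Lambda_p$ in the Heisenberg group. Since $p$ is odd, the preimage of $\mathrm{Sp}(\Lambda_p)$ in the metaplectic double cover acts on this vector by $\pm1$. The group $G'(\Q_p)$ is perfect, so its splitting lands in the double cover. Hence the stabilizer of $\Lambda_p$ in $G'(\Q_p)$ acts on $\varphi_p\otimes\varphi_p'$ by a character of order at most $2$. This is why we allowed a double cover in \S\ref{ss:groups}.

At infinity we use the Fock model at a base point of $\fH$; see \cite[Chapter VIII]{BW}. Write $V\otimes\C=V^+\oplus V^-$ for the eigenspaces of the complex structure. Choose a basis $z_1,\dots,z_6,w$ of $V^+$ adapted to $B\oplus K^5$, such that $z_1,w\in B\otimes\C$ and $K$ acts on all the $z_a$ through the same embedding. Let $z_a^*,w^*\in V^-$ be the dual basis.

The Fock space is $\mathcal F=\C[z_1,\dots,z_6,w]$. The maximal compact subgroup $U=\mathrm S(\mathrm U(6)\times\mathrm U(1))$ acts by its natural action twisted by $(\det V^+)^{1/2}$. On $U$ this twist is the character of the line $\C w$. The complexified Lie algebra of $G'(\R)$ is $\mathfrak u\oplus\mathfrak p^+\oplus\mathfrak p^-$. Up to fixed nonzero constants, it acts as follows.
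\begin{itemize}
\item The space $\mathfrak p^+$ has a basis $X_1,\dots,X_6$. The element $X_a$ acts on $\mathcal F$ as multiplication by $z_aw$, and sends $z_b^*$ to $\delta_{ab}w$.
\item The space $\mathfrak p^-$ acts on $\mathcal F$ by the operators $\partial_{z_a}\partial_w$, and kills $V^-$.
\end{itemize}

For a vector $\varphi$ in the part of $\Omega_B$ away from $p$ and $\infty$, put
\[\theta_\varphi(g)=\Theta_B\bigl(g\cdot(z_1^2\otimes\varphi_p\otimes\varphi)\bigr),\qquad g\in G(\R).\]
The vector $z_1^2$ is a lowest weight vector of weight $3$ for $G(\R)$. So $\theta_\varphi$ is a holomorphic modular form of weight $3$.

\begin{prop}\label{prop:theta}
All the Eichler--Shimura classes attached to $\theta_\varphi$ and $\overline{\theta_\varphi}$ are $p$-algebraic.
\end{prop}
\begin{proof}
Define $c:\mathfrak p^+\oplus\mathfrak p^-\to\mathcal F\otimes V$ by
\[c(X_a)=\sum_{b=1}^6z_az_b\otimes z_b^*,\qquad c(\mathfrak p^-)=0.\]
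The tensor $\sum_b z_b\otimes z_b^*$ is $U$-invariant, and the twist on $\mathcal F$ supplies the character of $w$. So $c$ is $U$-equivariant. The element $X_e\,c(X_a)$ is a fixed linear combination of $\sum_bz_ez_az_bw\otimes z_b^*$ and $z_az_e\otimes w$, so it is symmetric in $a$ and $e$. Also $\mathfrak p^-$ kills $c(X_a)$. Hence $c$ is a relative Lie algebra cocycle.

Choose a vector $\varphi'$ away from $p$ and $\infty$ such that
\[\Theta'(1\otimes\varphi_p'\otimes\varphi')=1.\]
This is possible because a nonzero theta function on a complex torus cannot vanish at all torsion points of order prime to $p$. For a suitable $M$ prime to $p$, the group $\Delta(M)$ fixes $\varphi\otimes\varphi'$. A subgroup $\Delta$ of index at most $2$ then also fixes $\varphi_p\otimes\varphi_p'$.

With these vectors at the finite places, $\Theta_V$ maps $\mathcal F$ equivariantly to $C^\infty(\Delta\backslash G'(\R))$. The image of $c$ defines a class
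\[\xi\in H^1(\Delta,V\otimes\C)=H(Y,A).\]
Restrict $\xi$ to $\G=\Delta\cap G(\Q)$ and project $V$ onto $B$. Only the term $X_1\mapsto z_1^2\otimes z_1^*$ survives. The resulting class $x$ is the Eichler--Shimura class of $\theta_\varphi$ in the copy $\C z_1^*+\C w$ of the standard representation.

Let $\cC$ be a test curve for $\G$. The pullback of $A$ to its generic fibre is isogenous to $\cA\times E_K^5$. After enlarging $\cO$, it therefore has good reduction at the generic point of $\cC_k$. Since $\bar\cY$ is proper, the map to $Y$ extends over that point, and the image lies over $\mathcal S$. The image is not a closed point, because $\cA$ is not isotrivial on $\cC_k$. After shrinking $\cC$ we obtain a morphism $\cC\to\cY$.

By functoriality, $\spe(x)^{\rm t}$ is obtained from $\spe(\xi)^{\rm t}$ by pullback to $\cC_k$ and projection to $\cA$. Proposition \ref{prop:sixfold} shows that $\spe(\xi)^{\rm t}\in P(\cY_k,A)$. Hence $x$ is $p$-algebraic.

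The same argument applies to the complex conjugate of $\xi$. Right multiplication by $B\otimes\C$ then gives the classes in the other copy of the standard representation.
\end{proof}

\subsection{Nonvanishing}
We recall the theta correspondence for the pair $K^1=\mathrm U(1)$ and $\mathrm U(B)$, with trivial splitting character on $K^1$. Let $\mu\ne1$ be an automorphic character of $K^1$, and put $\mu_K(x)=\mu(x/\bar x)$.
\begin{itemize}
\item[(i)] At a finite place $v\nmid D$, every local character has a nonzero lift. At $v\mid D$, every nontrivial character does. This follows from the conservation relation \cite{SZ}: the dimensions of first occurrence in the two even Witt towers add up to $4$, and only the trivial character occurs in dimension $0$.
\item[(ii)] The global lift of $\mu$ is cuspidal. It is nonzero if all local lifts are nonzero and $L(1,\mu_K)\ne0$. This is the Rallis inner product formula \cite[Theorem 1.3]{GQT}, in the case where the dimensions differ by one. The condition on $L(1,\mu_K)$ always holds, by Hecke's theorem.
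\item[(iii)] At almost all places, the restriction of the lift to $G$ has the projective Satake parameter of the representation induced from any $\psi$ with $\psi|_{K^1}=\mu^{\pm1}$. This is the classical computation for binary theta series.
\end{itemize}

\begin{lemma}\label{lem:nonzero}
Let $\pi$ be as in Theorem \ref{thm:sp}. Then $K$ embeds in $B$, and $S(\pi)$ contains a nonzero form $\theta_\varphi$.
\end{lemma}
\begin{proof}
Let $\pi$ come from $\psi$, and put $\mu=\psi|_{K^1(\Ad)}$. At a finite place $v$, the representation induced from $\psi_v$ is square integrable exactly when $K_v$ is a field and $\mu_v\ne1$, and it is then supercuspidal. This happens at every $v\mid D$, so $K$ embeds in $B$. It does not happen at $p$, so $\mu_p=1$.

An element $u\in K^1(\R)$ acts on $z_1^aw^b$ by $u^{a-b}$, for a suitable identification of $K\otimes\R$ with $\C$. Since $\pi$ has weight $3$, we have $\mu_\infty(u)=u^{\pm2}$. Replacing $\psi$ by its Galois conjugate inverts $\mu$ and does not change $\pi$. So we may assume that $z_1^2$ has character $\mu_\infty$.

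In the Schr\"odinger model attached to the isotropic lines of \S\ref{ss:groups}, $\varphi_p$ is the characteristic function of an $O_{K,p}$-lattice. It is therefore fixed by $K^1(\Q_p)$, and so has character $\mu_p$.

By (i) and (ii), the map sending $\phi\in\Omega_B$ to the function
\[g\longmapsto\int_{K^1(\Q)\backslash K^1(\Ad)}\Theta_B\bigl((g,u)\cdot\phi\bigr)\,\mu(u)^{-1}\,du\]
on $\mathrm U(B)(\Ad)$ is nonzero. At $v=p$ and $v=\infty$ the group $K^1(\Q_v)$ is compact, and the $\mu_v$-eigenspace of the Weil representation is irreducible by Howe duality. Hence the function is nonzero for some $\phi=z_1^2\otimes\varphi_p\otimes\varphi_0$. By weak approximation at $p$ and $\infty$, we may translate $\varphi_0$ so that its value at $g=1$ is nonzero.

The integral is a finite sum of translates of $\varphi_0$. Its restriction to $G(\R)$ is thus a nonzero cusp form $\theta_\varphi$. By (iii), each of its components belongs to a representation with the same adjoint Satake parameters as $\pi$ at almost all places. Such a representation is a twist of $\pi$ \cite[Theorem 4.1.2]{Ra}. So $\theta_\varphi\in S(\pi)$.
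\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sp}]
Consider the forms $f\in S(\pi)$ such that all classes attached to $f$ and $\bar f$ are $p$-algebraic. By Lemma \ref{lem:level}, this condition does not depend on the level, and it defines a $B^+$-stable subspace. The subspace is nonzero by Proposition \ref{prop:theta} and Lemma \ref{lem:nonzero}. By Lemma \ref{lem:irr} it is all of $S(\pi)$.
\end{proof}

\section{Proofs of the main results}\label{S:proofs}
\subsection{Good reduction}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\G=\G(N)$. The smooth proper model of $X$ is a test curve, and $\spe:H(\G)\to H(X_k,\cA)$ is an isomorphism. The sheaf $V_\ell\cA$ has no invariants, so $\cA(k(X))=\cA(X_k)$ is finitely generated by the Lang--N\'eron theorem. The Kummer map identifies $\cA(X_k)\otimes\bar\Q_\ell$ with $P(X_k,\cA)$.

Every $\pi$ of principal level $N$ is unramified at $p$. If it has CM by a field in which $p$ is inert, then Theorem \ref{thm:sp} and (a) give $\spe H(\pi,\G)\subset P(X_k,\cA)$. Counting dimensions in \eqref{eq:ES} proves (1).

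Suppose that $p$ is not exceptional. Then the non-CM representations contribute nothing to $H(X_k,\cA)^{\rm t}$. By (b), neither do those with CM by a field in which $p$ splits. A field ramified at $p$ cannot occur at this level. Therefore \eqref{eq:rank} is an equality, and
\begin{equation}\label{eq:tate}
\cA(X_k)\otimes\bar\Q_\ell\ \cong\ H(X_k,\cA)^{\rm t}.
\end{equation}
For a model over $\F_q$ we have
\[L(\cA/\F_q(X),s)=\det\bigl(1-q^{1-s}\mathrm{Frob}_q\mid H(X_k,\cA)\bigr).\]
Frobenius has finite order on the left side of \eqref{eq:tate}. So the multiplicity of its eigenvalue $1$ is the rank of $\cA(\F_q(X))$. By Kato and Trihan \cite{KT}, for an abelian variety over a global function field, equality of the algebraic and analytic ranks implies the finiteness of the Tate--Shafarevich group and the formula for the leading coefficient. This proves (2).

For (3), fix one of the finitely many non-CM eigenforms. If one root of its Hecke polynomial is $p$ times a root of unity, so is the other. Then
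\[\frac{a_p^2}{\varepsilon(p)p^2}=2+\zeta+\zeta^{-1}\]
for a root of unity $\zeta$ of degree at most $2$ over the Hecke field. There are finitely many such $\zeta$.

By Ribet \cite{Ri}, every open subgroup of the image of $\rho_\pi$ is Zariski dense in $\mathrm{GL}_2$. Each level set of $\operatorname{tr}^2/\det$ in the image is thus a closed analytic subset with empty interior, and has Haar measure zero. The Chebotarev density theorem gives (3).
\end{proof}

\subsection{Igusa curves}
\begin{proof}[Proof of Theorem \ref{thm:igusa}]
Put $\G=\G(N)\cap\G_1(p)$. Let $H'\subset H(\G)$ be the part coming from forms with CM by fields ramified at $p$. Its dimension is twice the bound in the theorem.

Let $\pi$ contribute to $H'$. Then $\pi_p$ has a vector fixed by the pro-$p$ Iwahori subgroup of $\mathrm{SL}_2(\Q_p)$, so it is not supercuspidal. It is therefore a principal series whose two characters differ by the ramified quadratic character of $K_p$. In particular it has no vector fixed by the Iwahori subgroup of $\mathrm{SL}_2(\Q_p)$.

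Assume first that $N\ge3$. Over $\cO\supset\Z_p[\zeta_p]$, the curve $X_\G$ has a semistable model whose special fibre consists of two Igusa curves crossing at the supersingular points; see \cite[Chapter 13]{KM} and \cite{Bu}. Removing the nodes and cusps, and keeping one component at a time, gives two test curves $\cC_1$ and $\cC_2$. We claim that
\begin{equation}\label{eq:inj}
\spe:H'\longrightarrow H(\cC_{1,k},\cA)\oplus H(\cC_{2,k},\cA)
\end{equation}
is injective.

The kernel of this map on $H(\G)$ is the image of the first cohomology of the nearby cycles with supports at the nodes. Each node contributes its vanishing cycle tensored with the fibre of $V_\ell\cA$. The diamond operators at $p$ fix each node and both of its branches. They act trivially on the fibre, because $\cA$ comes from level $N$. So they act trivially on the kernel. By the previous paragraph they have no invariants in $H'$, which proves the claim. For $N\le2$, the claim follows by pulling back to level $3N$.

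By Theorem \ref{thm:sp} and (a), the image of \eqref{eq:inj} is spanned by linear combinations of Kummer classes. The ranks of $\cA$ over the two components therefore add up to at least $\dim H'$. The Atkin--Lehner map at $p$ exchanges the components and is covered by an isogeny of $\cA$. So the two ranks are equal, and the inequality follows.

Now take $D=N=1$ and $p\equiv3\bmod4$. Then $\cA$ is the square of the universal elliptic curve. If $h$ is the class number of $\Q(\sqrt{-p})$, there are $h$ Hecke characters of conductor $1$ with $\psi((\alpha))=\alpha^2$. They give $h$ distinct newforms in $S_3(\G_1(p))$. Hence $\cA$ has rank at least $2h$, and the elliptic curve has rank at least $h$.
\end{proof}

\section{Further consequences}\label{S:further}
\subsection{The Tate conjecture for the total space}
\begin{cor}
Under the hypotheses of Theorem \ref{thm:main}(2), the total space of $\cA$ over $X_k$, a smooth projective threefold, satisfies the Tate conjecture in every codimension.
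\end{cor}
\begin{proof}
Let $f:\cA\to X_k$ be the structure map. Multiplication by integers on the fibres splits $H^2(\cA,\bar\Q_\ell(1))$ into
\[H^2(X_k,\bar\Q_\ell(1))\ \oplus\ H^1(X_k,R^1f_*\bar\Q_\ell(1))\ \oplus\ H^0(X_k,R^2f_*\bar\Q_\ell(1)).\]
The first summand is spanned by a fibre. The third is spanned by the reductions of the divisor classes $\operatorname{trd}(xb\bar y)$, where $b\in B$ has trace zero. The polarization identifies the second with $H(X_k,\cA)$. Under this identification, the Kummer class of a section is, up to sign, the class of the associated line bundle. So \eqref{eq:tate} gives the conjecture for divisors. The hard Lefschetz theorem gives it in codimension $2$.
\end{proof}

\subsection{Remaining cases}
We do not prove BSD at the exceptional primes. The classes we extend to the sixfold are theta classes, and these reach only CM forms. At an exceptional prime, \eqref{eq:rank} accounts for the CM part of the analytic rank and no more. The prime $2$ is excluded because the double cover in \S\ref{S:unitary} could be wildly ramified.

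CM forms of odd weight greater than $3$ also give Tate classes in the groups $H^1(X_\G,V^k(\G)_\ell)$ of \cite{HLLT}. The cycles they predict have codimension greater than one. Proposition \ref{prop:lef} applies only to sections of abelian schemes, so it does not construct them.

\end{document}
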